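\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\Mh}{\cM_{har}}
\newcommand{\MD}{\cM_{Dol}}
\newcommand{\MB}{\cM_{B}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\hn}{\hat{\nabla}}
\newcommand{\spq}{/\!\!/}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\im}{Im}
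\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\St}{St}

\title{The metric completion of wild Hitchin moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the metric completion of the hyperk\"ahler moduli space of
wild harmonic bundles on a curve, for arbitrary fixed singularities:
ramification and nilpotent residues are allowed. It is the closure of the
stable locus in the moduli space of polystable Higgs bundles with residues
in the closures of the given orbits. This gives a necessary and sufficient
condition for completeness.

We also prove that the nonabelian Hodge correspondence is a homeomorphism
from this singular moduli space onto a wild character variety.
\end{abstract}

\section*{Introduction}

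Nonabelian Hodge theory on a punctured curve relates meromorphic
connections and meromorphic Higgs bundles through the harmonic bundles
which underlie both. Near a puncture, the eigenvalues of the Higgs field
have polar parts
\begin{equation}\label{omega}
\omega_k=dq_k+\lambda_k\frac{dz}{z},
\end{equation}
where $q_k$ is a polynomial without constant term in a root of $1/z$.
Biquard and Boalch \cite{BB04}, after Sabbah \cite{Sa99}, established the
correspondence when no root is needed (the unramified case), and constructed
hyperk\"ahler metrics on the moduli spaces. They proved that the metric is
complete if, in addition, the residues are semisimple and there is no
strictly polystable point.

We remove these three hypotheses, and identify the missing points when the
metric is incomplete. A \emph{type} consists of the $\omega_k$, the
parabolic weights, their multiplicities, and the conjugacy classes of the
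nilpotent parts of the residues (see section \ref{s_data}). Let $\cM$ be the
moduli space of stable parabolic Higgs bundles of degree zero and of a given
type. Let $\MD\supset\cM$ be the moduli space of polystable ones, in which the
nilpotent parts may lie in the closures of the given classes.

\begin{theorem}\label{th:main}
For every type, $\cM$ is a hyperk\"ahler manifold for the $L^2$-metric. The
identity of $\cM$ extends to a homeomorphism from its metric completion onto
its closure in $\MD$. This closure is the union of the connected components
of $\MD$ which meet $\cM$. Closed balls in the completion are compact.

In particular, the metric is complete if and only if these components
contain no strictly polystable point and no point with a smaller nilpotent
class.
\end{theorem}

Multiplying the Higgs field by a constant of modulus one changes neither the
metric nor the space $\MD$. For all but finitely many constants, it arranges
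that for integers $n_k$ bounded in absolute value by the rank,
\begin{equation}\label{phase}
\im\sum n_k\lambda_k=0\quad\Longrightarrow\quad\sum n_k\lambda_k=0 .
\end{equation}
We make this normalization throughout. The type then determines an affine
variety $\MB$, the twisted wild character variety of \cite{BY15} with formal
monodromy in the closure of a conjugacy class.

\begin{theorem}\label{th:homeo}
For every type, normalized by (\ref{phase}), the correspondence
$\MD\to\MB$ is a homeomorphism, and $\MB$ is normal. Hence the metric
completion of $\cM$ is homeomorphic to a union of irreducible components of
$\MB$.
\end{theorem}

\begin{corollary}\label{th:cor}
If the genus is at least $2$, or if there is no strictly polystable point,
the completion of $\cM$ is the whole of $\MD$. In genus at least $2$, a
nonempty $\cM$ is complete if and only if all residues are semisimple and
there is no strictly polystable point.
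\end{corollary}

So the sufficient condition of \cite{BB04} is necessary in genus at least
$2$. It is not necessary in genus $0$: section \ref{s_proof} ends with a
complete example with nilpotent residues. We do not decide whether $\MD$ is
always connected in genus $0$ and $1$ (for the tame case see \cite{Sh26}), and
we consider only the group $GL_r$.

The correspondence itself, as a bijection, is due in full generality to
Mochizuki \cite{Mo11,Mo21}, and we rely on his results. The hyperk\"ahler
metric with nilpotent residues is asserted in \cite{BB04} in the unramified
case, with an indication of how to combine the proof with \cite{Bi97}. Ramified
cases of low rank are studied in \cite{CL22,Ca26}, and a construction for
principal bundles is sketched in \cite{HS24}. We give a different construction,
which needs no local model. Kronheimer's metrics on nilpotent orbits
\cite{Kr90} are the prototype of the incompleteness caused by residues. The
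correspondence is known to be a homeomorphism for compact varieties
\cite{Si94} and for logarithmic singularities with nilpotent residues
\cite{BBT24,Tr26}. The new results here are the description of the completion,
and the homeomorphism for irregular types, singular points included.

The main step is a quadratic isoperimetric inequality for the K\"ahler form of
$\cM$, uniform up to the singular points. Inequalities of this kind for free
actions in finite dimension appear in \cite{Zi09}. By Morrey's classical
argument, it makes holomorphic discs uniformly H\"older, and one can then
work on a resolution of $\MB$ (compare \cite{Li21}).

Section \ref{s_data} states the results that we use. We prove compactness in
section \ref{s_compact}, develop the linear analysis in section
\ref{s_analysis}, and construct the metric in section \ref{s_moduli}. The
isoperimetric inequality is in section \ref{s_iso}. Sections \ref{s_B} and
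\ref{s_Dol} study $\MB$ and $\MD$, and the theorems are proved in section
\ref{s_proof}.

\section{Local data}\label{s_data}

Let $X$ be a compact connected Riemann surface, $P$ a nonempty finite subset,
and $X^*=X-P$. Near a puncture write $z=e^{-y+i\vartheta}$. We use a conformal
metric on $X^*$ equal to $dy^2+d\vartheta^2$ on the ends, and write $X_R$ for
the complement of the ends $\{y>R\}$. On an end we identify $(1,0)$-forms with
their coefficient on $dz/z$.

A \emph{harmonic bundle} is a hermitian bundle $(E,h)$ of rank $r$ on $X^*$
with a flat connection $D=\nabla+\phi$, where $\nabla$ is unitary, $\phi$ is
selfadjoint, and $\nabla^*\phi=0$. Its Higgs structure is
$\db=\nabla^{0,1}$, $\theta=\phi^{1,0}$. It is \emph{wild} if the
characteristic polynomial of $\theta$ is meromorphic. On a finite cover of an
end, the eigenvalues of $\theta$ are then $\omega_k+o(1)$, for distinct forms
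(\ref{omega}) with multiplicities $r_k$. This gives a holomorphic
decomposition $E=\oplus E_k$ with projectors $\pi_k$. The index $k$ runs over
all punctures, and Galois conjugates are counted separately. Local
calculations are made on the cover; sums over $k$ descend to $X^*$.

We use the following results of Mochizuki, see \cite[chapters 7 and 8]{Mo11}
and \cite[theorem 1.1]{Mo21}. The tame case is in \cite{Si90}.

\begin{enumerate}
\item[(i)] The growth of holomorphic sections extends $(E,\db,\theta)$ to a
parabolic Higgs bundle on $X$. It is \emph{good}: the $\pi_k$ preserve the
filtration, and $\theta-\omega_k$ is logarithmic on $E_k$. Similarly $(E,D)$
extends to a good parabolic meromorphic connection. Both constructions are
bijections from isomorphism classes of wild harmonic bundles to those of
polystable good objects of degree zero. Indecomposable harmonic bundles
correspond to stable objects.
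\end{enumerate}

The bundle $E_k$ is defined on the cover $z=w^{m_k}$, where $m_k$ is the
ramification index of $q_k$. There it has graded pieces $\Gr_\alpha E_k$,
$0\leq\alpha<1$, corresponding to the growth $|w|^\alpha$. The residue of
$\theta-\omega_k$ on this piece is a nilpotent endomorphism $N_{k,\alpha}$. The
\emph{type} is the list of the $\omega_k$, the dimensions of the
$\Gr_\alpha E_k$, and the conjugacy classes of the $N_{k,\alpha}$.

\begin{enumerate}
\item[(ii)] The exponential factors of $D$ are the $e^{-2q_k}$. To
$\Gr_\alpha E_k$ corresponds a graded piece of the formal local system, of
weight $-2\re\lambda_k$. On it the formal monodromy around the $m_k$-fold cover
has the eigenvalue $\exp(-2\pi i\alpha+4\pi m_k\im\lambda_k)$ and the Jordan
type of $N_{k,\alpha}$. On a small sector, in a flat frame adapted to the
Stokes filtration and to these pieces, $h$ is at distance $o(y)$ from the
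diagonal metric with norms $\exp(-2\re q_k+2y\re\lambda_k)$.
\end{enumerate}

Fix a type. Let $\Mh$ be the set of classes of wild harmonic bundles of this
type, except that each $N_{k,\alpha}$ may lie in the closure of its class. We
give it the topology of $C^\infty_{loc}$ convergence on $X^*$ modulo unitary
gauge transformations. We identify $\cM$ with the subset of indecomposable
bundles of the exact type.

By \cite[theorem 1]{BY15}, framed Stokes local systems with the given
exponential factors form a smooth affine variety $\cR$. It is a twisted
quasi-Hamiltonian space for a product $H$ of general linear groups, and the
moment map $\mu$ is the formal monodromy. By (ii), the type determines a
twisted conjugacy class $\cC$. Set
$$\MB=\mu^{-1}(\bar\cC)\spq H,$$
with its reduced structure. Its points are the semisimple Stokes local
systems with formal monodromy in $\bar\cC$. The irreducible ones with formal
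monodromy in $\cC$ form a smooth Zariski open subset $\MB^\circ$.

By (\ref{phase}), distinct pieces in (ii) with the same $q_k$ have distinct
eigenvalues, so the Stokes local system determines the parabolic structure.
Consider a subconnection, with multiplicities $r'_k$. The product of the
determinants of its formal monodromies has modulus one, so
$\im\sum r'_k\lambda_k=0$. By (\ref{phase}) its degree
$-2\re\sum r'_k\lambda_k$ vanishes. Thus polystable means semisimple, and (i)
with the Riemann--Hilbert correspondence gives a bijection
$$\St:\Mh\longrightarrow\MB,\qquad \St(\cM)=\MB^\circ .$$

\section{Compactness}\label{s_compact}

Let $\cB$ be the set of meromorphic characteristic polynomials $\chi$ with
roots $\omega_k+o(1)$ of multiplicities $r_k$. The condition says that, for
each $k$, the polynomial
$$\chi(\omega_k+\eta)\prod_{q_l\neq q_k}(\omega_k-\omega_l)^{-r_l}$$
in $\eta$ has holomorphic coefficients on the covering disc, and equals
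$\prod_{q_l=q_k}(\eta+\lambda_k-\lambda_l)^{r_l}$ at the origin (the products
are over one puncture). So $\cB$ is a finite dimensional affine space. By
Rouch\'e's theorem, on a bounded subset of $\cB$ the roots are
$\omega_k+O(e^{-\epsilon y})$ uniformly.

Choose any ordering of the $E_k$, and let $p_k$ be the orthogonal projectors
obtained from $E=\oplus E_k$ by the Gram--Schmidt process.

\begin{lemma}\label{l_main}
Given a bounded subset of $\cB$, there are $y_0$ and $C$ such that every
harmonic bundle with characteristic polynomial in this subset satisfies, for
$y\geq y_0$,
$$|F_\nabla|=|[\theta,\theta^*]|\leq C/y^{2},$$
$$\Big|\theta-\sum\omega_kp_k\Big|+\Big|\theta-\sum\omega_k\pi_k\Big|
+|\pi_k-p_k|+|D\pi_k|+|\nabla p_k|\leq C/y .$$
\end{lemma}
\begin{proof}
The first line is Simpson's main estimate, in the wild form of
\cite[section 7.2]{Mo11}. Its constants depend only on the rank, the
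$\omega_k$, and the above bound on the roots.

If a matrix $f$ is upper triangular in a unitary frame, its strictly
triangular part is $O(|[f,f^*]|^{1/2})$ (Henrici's inequality). This bounds
the first term of the second line. The $\omega_k$ stay a definite distance
apart, so Cauchy's formula for $\pi_k$ and $(\theta-\omega_k)\pi_k$ bounds the
next two.

Since $\db\pi_k=0$, we have $\nabla^*\nabla\pi_k=O(y^{-2})$. The interior
gradient estimate for $\pi_k-\pi_k^*=O(1/y)$ gives
$\nabla(\pi_k-\pi_k^*)=O(1/y)$, and the $(1,0)$-part of this form is
$\nabla\pi_k$. The bound on $\nabla p_k$ follows. Finally
$[\phi,\pi_k]=[\theta^*,\pi_k]$ is off-diagonal, and $\ad\theta$ has a
bounded inverse on off-diagonal blocks. We conclude from
$[\theta,[\theta^*,\pi_k]]=[[\theta,\theta^*],\pi_k]$.
\end{proof}

\begin{lemma}\label{l_proper}
The characteristic polynomial $\Mh\to\cB$ is proper, and $\St$ is continuous.
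\end{lemma}
\begin{proof}
Take a sequence with bounded characteristic polynomials. On compact subsets
of $X^*$, the Higgs fields, hence the curvatures, are bounded
\cite[section 2]{Si90}. By Uhlenbeck's theorem and elliptic regularity, a
subsequence converges to a harmonic bundle with characteristic polynomial in
$\cB$. The monodromies converge. We show that the Stokes filtrations do too.

Fix a ray on which the leading terms of the nonzero $q_k-q_l$ have nonzero
real part. A step of the Stokes filtration corresponds to a set $S$ of indices
such that $a-b\to+\infty$ along the ray, where
$$a=\min_{k\in S}2\re\partial_yq_k,\qquad b=\max_{k\notin S}2\re\partial_yq_k .$$
For a flat section $s$, put $u=\sum_{k\in S}\pi_ks$ and $v=s-u$. Apply lemma
\ref{l_main} with $S$, and then its complement, first in the ordering. This
gives
$$|u|'\leq(C-a)|u|+C|v|,\qquad |v|'\geq-(C+b)|v|-C|u| .$$
Beyond some $y_1$, uniform in the sequence, the cone $|v|>|u|$ is therefore
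invariant, and in it $|v|'\geq-(2C+b)|v|$. A section which never enters the cone
satisfies $|u|'\leq(2C-a)|u|$. By (ii), the step of the filtration consists
exactly of the sections with $|v|\leq|u|$ for all $y\geq y_1$. This condition
passes to the limit, and the dimension is constant, so the steps converge.

The Stokes representation depends algebraically on the monodromy and on the
filtrations along finitely many such rays: the equivalence of the two
descriptions \cite{Bo21} is, at each puncture, a bijective morphism of smooth
varieties. So, in suitable framings, the points of $\cR$ converge. The formal
monodromy of the limit lies in $\bar\cC$, and by (ii) and (\ref{phase}) the
limit belongs to $\Mh$.
\end{proof}

\section{Analysis on the curve}\label{s_analysis}

Fix a harmonic bundle in $\cM$. For a section $s$ of $\End E$, put
$\hn s=(\nabla s,[\phi,s])$. The Laplacian $\Box=D^*D=\hn^*\hn$ commutes with
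$s\mapsto s^*$ and satisfies, with $\Delta=d^*d$,
\begin{equation}\label{kato}
\Delta|s|\leq|\Box s|,\qquad
\Delta|s|^2+2|\hn s|^2=2\re\langle\Box s,s\rangle .
\end{equation}
Points have zero capacity: there are cut-off functions tending to $1$ whose
differentials tend to $0$ in $L^2$. They justify the integrations by parts
below, in which a bounded section is paired with an $L^2$ form.

Fix a nonzero bump function $\varrho\geq0$ on $X^*$. The equation
$(\Delta+\varrho)u=f$ is conformally invariant when $f$ and $\varrho$ are regarded as
densities. Let $G$ be its Green operator on the compact surface $X$. Define
Banach spaces of $\End E$-valued sections and $1$-forms by
\begin{align*}
\cK&=\{f:\ G|f|\textrm{ is bounded}\},\\
\cS&=\{s\in L^\infty:\ |\hn s|^2\in\cK,\ \Box s\in\cK\},\\
\cL&=\{b:\ |b|^2\in\cK,\ D^*b\in\cK\}.
\end{align*}
We have $\cK\subset L^1$ and $\cL\subset L^2$. By the Leibniz rule and the
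Cauchy--Schwarz inequality, $\cS$ is a Banach algebra, $\cL$ is a bimodule over
it, and $D$ maps $\cS$ to $\cL$.

\begin{lemma}\label{l_fred}
The operator $\Box:\cS\to\cK$ has the scalars as kernel, and its image is
$\{f:\int\tr f=0\}$.
\end{lemma}
\begin{proof}
For bounded $f$, solve $(\Box+\varrho)s=f$ on $X_R$ with Dirichlet condition, and
let $G_R\leq G$ be the scalar Dirichlet Green operator. By (\ref{kato}),
$$|s|\leq G|f|,\qquad G_R|\hn s|^2\leq\|s\|_\infty\, G|f| .$$
Truncating a general $f\in\cK$ and letting $R\to\infty$, we find that
$\Box+\varrho:\cS\to\cK$ is onto. It is injective by the maximum principle.
Multiplication by $\varrho$ is compact from $\cS$ to $\cK$, so $\Box$ has index
$0$. An element of the kernel has $\hn s=0$, and is scalar by
indecomposability. Finally $\int\tr\Box s=0$.
\end{proof}

Call a form \emph{moderate} if it and each of its derivatives is $O(e^{Ny})$
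for some $N$, and \emph{rapidly decreasing} if this holds for all negative
$N$. The coefficients of $D$ are moderate. So, by interior estimates on
exponentially small discs, the bounded or $L^2$ solutions of the elliptic
equations below are moderate.

\begin{lemma}\label{l_liouville}
If $\xi$ is a moderate section of $\End E$ with $\Box\xi=0$ and
$D\xi\in L^2$, then $D\xi=0$.
\end{lemma}
\begin{proof}
Put $b=D\xi$. On an end, let $n(y)$ and $B(y)$ be the $L^2$-norms of $\xi$ and
$b$ on the circle at height $y$, and $m=n^2$. Then $m''=2\oint|\hn\xi|^2$. If
$m$ is bounded on every end, then $m'\leq0$, and Stokes' formula gives
$\hn\xi=0$. So suppose that $m$ is unbounded on some end. We have
\begin{equation}\label{mprime}
nn'=\re\oint\langle\nabla_y\xi,\xi\rangle
=\re\oint\langle b_y,\xi\rangle-\oint\langle[\phi_y,\xi],\xi\rangle .
\end{equation}
On the circle, $\nabla_y\xi$ therefore has norm at least $|n'|$, and
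$[\phi_y,\xi]$ has norm at least $|n'|-B$. Hence $nn''\geq(|n'|-B)_+^2$. So $n$
is convex, eventually $n'\geq c>0$, and $(\log(n'/n))'\geq-2B/n$. Since
$B\in L^2(dy)$ and $n$ grows at least linearly, $B/n$ is integrable. Thus
$m\leq Cm'$ for large $y$.

Put $\xi_{kl}=p_k\xi p_l$. By lemma \ref{l_main},
$$\sum|\omega_k-\omega_l|^2|\xi_{kl}|^2\leq C\big(|[\phi,\xi]|^2+|\xi|^2\big),$$
$$|\langle[\phi_y,\xi],\xi\rangle|\leq
C\sum|\omega_k-\omega_l||\xi_{kl}|^2+C|\xi|^2/y .$$
If $q_k\neq q_l$ then $|\omega_k-\omega_l|\to\infty$, so these terms contribute
$o(1)(m''+m)$ to (\ref{mprime}). If $q_k=q_l$ and $k\neq l$, then
$\im(\lambda_k-\lambda_l)\neq0$ by (\ref{phase}). Let $Q$ multiply these
components by the sign of $\im(\lambda_l-\lambda_k)$ and kill the others. It is
selfadjoint and $\nabla Q=O(1/y)$, so
$\re\oint\langle\nabla_\vartheta\xi,Q\xi\rangle=O(m/y)$. Pairing
$b_\vartheta=\nabla_\vartheta\xi+[\phi_\vartheta,\xi]$ with $Q\xi$ gives
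$\oint|Q\xi|^2\leq C(Bn+m/y)$. Altogether
$$m'\leq o(1)(m''+m)+CBn .$$
Using $m\leq Cm'$, we get $m''\geq N(m'-CB^2)$ for every $N$ and large $y$.
Since $m'\to\infty$ and $B^2$ is integrable, $m'$ grows faster than any
exponential. This contradicts moderate growth.
\end{proof}

Let $H^1_{rd}$ and $H^1_{mod}$ be the cohomology groups of $D$ on rapidly
decreasing and on moderate $\End E$-valued forms. We recall that they compute
the cohomology of the corresponding sheaves of flat sections on the real
blow-up of $X$, and that they are dual under $\int\tr(a\wedge b)$
\cite{Ma91,Hi09}. The group $H^1_{mod}$ classifies first order deformations of
the Stokes local system. Those which preserve the class of the formal
monodromy form the image $T$ of $H^1_{rd}$. So $T$ is the tangent space of
$\MB^\circ$. Put
$$\cH=\{b\in L^2(\Omega^1\otimes\End E):\ Db=0,\ D^*b=0\}.$$
This space is preserved by the anticommuting complex structures $Ib=ib$ and
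$Jb=-*b^*$, and by $K=IJ$.

The next lemma is a form of the $L^2$-cohomology theorems of
\cite{Sa99,Mo11}.

\begin{lemma}\label{l_tangent}
Orthogonal projection of closed rapidly decreasing forms onto $\cH$ induces an
isomorphism $T\to\cH$.
\end{lemma}
\begin{proof}
By lemma \ref{l_fred}, the projection of $a$ is $a-D\xi$, where $\xi\in\cS$
solves $\Box\xi=D^*a$. It has the same class as $a$ in $H^1_{mod}$. By lemma
\ref{l_liouville}, $\cH\to H^1_{mod}$ is injective. So $T\to\cH$ is well
defined and injective. If $b\in\cH$ is orthogonal to its image, then $Jb$ pairs
to zero with $H^1_{rd}$. By duality its class in $H^1_{mod}$ vanishes, so
$b=0$.
\end{proof}

\section{The hyperk\"ahler metric}\label{s_moduli}

\begin{theorem}\label{t_hk}
The map $\St:\cM\to\MB^\circ$ is a homeomorphism. Under the identification of
lemma \ref{l_tangent}, the $L^2$-metric on $\cH$ is a smooth hyperk\"ahler
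metric on $\cM$, and $I$ is the complex structure of $\MB^\circ$.
\end{theorem}
\begin{proof}
Fix $D\in\cM$, and let $t$ be holomorphic coordinates on $\MB^\circ$ centred at
$\St(D)$. Lift the chart to $\cR$ so that the formal monodromy is constant. The
resulting Stokes local systems are obtained from that of $D$ by regluing with
a cocycle $c_{ij}(t)$ of flat automorphisms, on a finite cover of the real
blow-up. It is holomorphic in $t$, with $c_{ij}(0)=1$ and $c_{ij}-1$ rapidly
decreasing. Take a partition of unity $(\chi_l)$ and put
$u_i=\sum_l\chi_lc_{li}$. Then $u_j=u_ic_{ij}$, so for small $t$ the
connections $u_iDu_i^{-1}$ patch into a flat connection $D+a_t$. Here $a_t$ is
rapidly decreasing and holomorphic in $t$. (This is the $C^\infty$ description
of Stokes data of \cite{Bo01}.)

For $g=e^s$, with $s\in\cS$ selfadjoint, write $g(D+a_t)g^{-1}=D+b$. Then
$b=ga_tg^{-1}-(Dg)g^{-1}\in\cL$ depends analytically on $(t,s)$. Let $b^+$ and
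$b^-$ be its selfadjoint and skew parts. The harmonic equation for $D+b$ is
$$(D^*b)^+-\sum_i[b_i^-,b_i^+]=0 .$$
The left side is an analytic map to $\{f\in\cK:f=f^*,\ \int\tr f=0\}$, and its
derivative in $s$ at the origin is $-\Box$. Lemma \ref{l_fred} and the implicit
function theorem give solutions $D_t=D+b_t$, with $t\mapsto b_t\in\cL$ smooth.
Bounded weakly harmonic metrics on a surface are smooth. Interior estimates,
applied to difference quotients, show that the family is smooth in
$C^\infty_{loc}$.

We check that $D_t$ is the wild harmonic bundle attached to $t$. Both give
harmonic metrics $h'$, $h''$ on the same flat bundle. By (ii), and because $g$,
$u_i$ and their inverses are bounded, these metrics are at distance $o(y)$.
The subharmonic function $\log\tr(h'^{-1}h'')$ therefore extends to $X$ and is
constant. So $h'^{-1}h''$ is flat, and the harmonic bundles are isomorphic. Hence
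$\St^{-1}$ is continuous on $\MB^\circ$.

The spaces $\cS$ and $\cL$ are the same for all $D_t$, and $D_t^*D_t$ depends
smoothly on $t$. A derivative $\dot b$ of the family solves the linearized
equations $D_t\dot b=0$, $(D_t^*\dot b)^+=0$. So lemma \ref{l_fred} gives
\begin{equation}\label{horiz}
\dot b=v+D_t\xi,\qquad v\in\cH,\quad \xi\in\cS\textrm{ skew}.
\end{equation}
The form $\dot b$ differs from $g\dot a_tg^{-1}$ by an element of $D_t\cS$, so
$v$ is the image of the tangent vector under lemma \ref{l_tangent}.

Integration by parts shows that $ID_t\xi$, $JD_t\xi$ and $KD_t\xi$ are
orthogonal, for the real inner product, to all $L^2$ solutions of the
linearized equations. So the three K\"ahler forms $\Omega_I,\Omega_J,\Omega_K$
of $\cH$ are the pullbacks by $t\mapsto b_t$ of constant forms on $L^2$. They
are therefore smooth and closed. They determine the metric, which is
hyperk\"ahler by Hitchin's lemma \cite[lemma 6.8]{Hi87}.
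\end{proof}

Denote by $d$ the Riemannian distance, infinite between different components.
Integrating $\dot g=g\xi$ in (\ref{horiz}), we see that every path in $\cM$ has
a \emph{horizontal lift}: a path of connections whose velocity lies in $\cH$.
Its $L^2$-length is the length of the path.

\begin{lemma}\label{l_bounded}
A subset of $\cM$ of finite diameter is relatively compact in $\Mh$. If
$x_n,x'_n\in\cM$ converge in $\Mh$ and $d(x_n,x'_n)\to0$, their limits are
equal.
\end{lemma}
\begin{proof}
By horizontal lifting, $\|\phi\|_{L^2(X_R)}$ is $1$-Lipschitz on $\cM$. On a set
of finite diameter, $\int_{X_R}|\tr\theta^j|^{2/j}$ is thus bounded for each
$j$. Since $\tr\theta^j$ lies in a finite dimensional space, the characteristic
polynomials are bounded, and lemma \ref{l_proper} applies.

For the second statement take convergent representatives $D_n$, $D'_n$. There
are unitary $g_n$ with $g_nD_ng_n^{-1}-D'_n\to0$ in $L^2$. They are locally
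bounded in $L^2_1$, and a weak limit is an isomorphism between the limits.
\end{proof}

\section{An isoperimetric inequality}\label{s_iso}

\begin{theorem}\label{t_iso}
Every point $p\in\Mh$ has a neighborhood $U$ such that, on $U\cap\cM$, one has
$\Omega_I=d\Lambda$ for a $1$-form $\Lambda$ satisfying
$$|\Lambda|\leq C,\qquad\Big|\oint_\gamma\Lambda\Big|\leq C\,\ell(\gamma)^2$$
for every loop $\gamma$ in $U\cap\cM$, of length $\ell(\gamma)$.
\end{theorem}

We indicate the derivative along a tangent vector $v$ by a subscript. A direct
calculation gives $\Omega_I=2\re\Omega$, where
$$\Omega(v,w)=\int\tr(\theta_v\wedge\db_w-\theta_w\wedge\db_v).$$
The obvious primitive $\int\tr(\theta\wedge\db_v)$ has to be regularized. Take
$U$ compact, take $y_0$ large as in lemma \ref{l_main}, and write
$X_0=X_{y_0}$. Put
$$\theta^{ss}=\sum\omega_k\pi_k,\qquad
\psi=\theta\textrm{ on }X_0,\qquad
\psi=\theta-\theta^{ss}\textrm{ on the ends}.$$
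Then $|\psi|\leq C/y$ on the ends, so $\|\psi\|_{L^2}\leq C$. Define
$$\Lambda_0(v)=\int\tr(\psi\wedge\db_v),\qquad
\sigma(v,w)=\sum\omega_k\tr\big(\pi_k[\pi_{k,v},\pi_{k,w}]\big).$$

\begin{lemma}\label{l_lambda}
One has $|\psi_v|\leq C|\theta_v|$ pointwise, and in the charts of section
\ref{s_moduli},
$$d\Lambda_0=\Omega+\int_{\partial X_0}\sigma .$$
If $\xi$ is bounded and $\db\xi\in L^2$, then at any point of $U$,
\begin{equation}\label{vert}
-\int\tr(\psi\wedge\db\xi)=\int_{\partial X_0}\tr(\theta^{ss}\xi).
\end{equation}
\end{lemma}
\begin{proof}
Write $\pi_{k,v}=[\eta_v,\pi_k]$ with $\eta_v$ off-diagonal. Differentiating
$[\theta,\pi_k]=0$ shows that $[\eta_v,\theta]$ is the off-diagonal part of
$\theta_v$. By lemma \ref{l_main}, we get
$|\omega_k-\omega_l|\,|\pi_k\eta_v\pi_l|\leq C|\theta_v|$. This bounds
$\theta^{ss}_v=[\eta_v,\theta^{ss}]$, hence $\psi_v$. It also bounds
$\sigma(v,w)=-\tr([\theta^{ss},\eta_v]\eta_w)$ by $C|\theta_v||\theta_w|$, which
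is integrable.

Differentiating $\db\pi_k=0$ gives $\db\pi_{k,v}=-[\db_v,\pi_k]$, and so
$$\db\tr\big(\pi_k[\pi_{k,v},\pi_{k,w}]\big)
=\tr(\db_v\,\pi_{k,w}-\db_w\,\pi_{k,v}).$$
Hence $\tr(\theta^{ss}_v\wedge\db_w-\theta^{ss}_w\wedge\db_v)$ is the exterior
derivative of $\sigma(v,w)$ on the ends. Stokes' formula gives $d\Lambda_0$.
For (\ref{vert}), apply Stokes' formula to $\tr(\psi\xi)$ on $X_0$ and on the
ends separately. On each piece $\psi$ is holomorphic, and it tends to $0$ at
infinity.
\end{proof}

Next we find a primitive of the boundary term. Consider the affine Hilbert
space of $L^2_2$ connections over $X_0$, with the action of the $L^2_3$ unitary
gauge group. Let $D^p$ represent $p$, and let $\Gamma$ be the stabilizer of its
restriction to $X_0$. By the Coulomb slice theorem, every connection in an
invariant neighborhood $\cN$ of $D^p$ is $uD'u^{-1}$ with $D'$ in a small slice.
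Here $u$ is unique up to right multiplication by $\Gamma$, and can locally be
chosen smoothly.

For $z\in\partial X_0$, the spectral projector $\pi_k(z)$ is defined on $\cN$,
and $\pi_ku$ maps $E_k^p(z)$ isomorphically onto $E_k(z)$. Its determinant
locally trivializes the line bundle $\det E_k(z)$ over $\cN$. Let $\beta_k(z)$ be
the form, in this trivialization, of the connection induced by $\pi_k\circ d$.
Put
$$\beta=\int_{\partial X_0}\sum\omega_k\beta_k .$$

\begin{lemma}\label{l_beta}
The form $\beta$ is a well defined smooth invariant $1$-form on $\cN$, and
$d\beta=\int_{\partial X_0}\sigma$. On the infinitesimal gauge transformation
$-D\xi$ it takes the value $\int_{\partial X_0}\tr(\theta^{ss}\xi)$.
\end{lemma}
\begin{proof}
Replacing $u$ by $u\gamma$, with $\gamma$ a map to $\Gamma$, adds to $\beta$ the
expression $\int_{\partial X_0}\tr(\theta^{ss}\zeta)$, computed at $p$, where
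$\zeta=\gamma^{-1}d\gamma$. An element $\zeta$ of the Lie algebra of $\Gamma$
extends to a $D^p$-flat section on $X^*$. By analytic continuation it is also
$\nabla$-parallel. So the expression vanishes by (\ref{vert}).

The curvature of $\pi_k\circ d$ on $\det E_k(z)$ is
$\tr(\pi_k[\pi_{k,v},\pi_{k,w}])$. Along $-D\xi$, the derivative of $\pi_ku$ is
$\xi\pi_ku$, so $\beta_k=\tr(\pi_k\xi)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t_iso}]
Choose a ball around $D^p$ in $\cN$ on which $\beta$ and $d\beta$ are bounded.
Shrink $U$, keeping $y_0$, so that its points have representatives in the ball
of half the radius. By the two lemmas, $\Lambda_0-\beta$ vanishes on the vectors
$D\xi$ of (\ref{horiz}). So it descends to a primitive of $\Omega$ on
$U\cap\cM$. We take $\Lambda=2\re(\Lambda_0-\beta)$. Interior estimates give
\begin{equation}\label{interior}
\|v\|_{L^2_2(X_0)}\leq C\|v\|_{L^2}\qquad(v\in\cH)
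\end{equation}
uniformly for such representatives. Hence $\Lambda$ is bounded, and it remains
to treat loops of small length $\ell$.

Lift the loop horizontally to a path $D_s$, $0\leq s\leq1$. By
(\ref{interior}) it stays in the ball. We have $D_1=gD_0g^{-1}$ for a unitary
$g$. Below, $D$, $\nabla$, $\db$, $\psi$ and $\theta^{ss}$ refer to $D_0$. From
(\ref{interior}) and the bound on $\psi_v$,
\begin{equation}\label{gsmall}
\|\nabla g\|_{L^2}+\|[g,\psi]\|_{L^2}+\|Dg\|_{L^2_2(X_0)}\leq C\ell .
\end{equation}
Also $\|\psi_s-\psi\|_{L^2}\leq C\ell$, and therefore
\begin{equation}\label{first}
\int_0^1\Lambda_0(\dot D_s)\,ds=-\int\tr\big(\psi\wedge(\db g)g^{-1}\big)+O(\ell^2).
\end{equation}

By (\ref{gsmall}) the eigenvalues of $g$ vary by $O(\ell)$ on $X_0$. After
multiplying $g$ by a constant, we may suppose that on $X_0$ they stay at distance
at least $2c$ from $-1$, where $c$ depends only on $r$. On the ends they may
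wander around the circle, so we use an approximate logarithm. Fix a smooth
imaginary function $f$ on the circle, equal to $\log$ at distance at least $c$
from $-1$. Fix a smooth $\tau_0\geq0$, equal to $1$ within distance $c$ of $-1$
and to $0$ at distance at least $2c$. Put
$$\xi=f(g),\qquad\tau=\tr\tau_0(g).$$

In a unitary frame in which $g$ is diagonal at a given point, with entries
$g_a$, the entry $(\db\xi)_{ab}$ is $(\db g)_{ab}$ times the divided difference
of $f$ at $g_a,g_b$. This divided difference is
$g_b^{-1}+O(|g_a-g_b|+\tau)$. Since $(g_b-g_a)\psi_{ba}=[g,\psi]_{ba}$, we obtain
$$\big|\tr\big(\psi\wedge((\db g)g^{-1}-\db\xi)\big)\big|
\leq C\big(|[g,\psi]|+\tau|\psi|\big)|\nabla g| .$$
The function $\tau$ vanishes on $X_0$, and $|d\tau|\leq C|\nabla g|$. Hardy's
inequality on the ends gives
$$\|\tau\psi\|_{L^2}\leq C\|\tau/y\|_{L^2}\leq C\|d\tau\|_{L^2}\leq C\ell .$$
With (\ref{gsmall}), (\ref{first}) and (\ref{vert}), this yields
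\begin{equation}\label{second}
\int_0^1\Lambda_0(\dot D_s)\,ds=\int_{\partial X_0}\tr(\theta^{ss}\xi)+O(\ell^2).
\end{equation}

On $X_0$ we have $g=e^\xi$, and Cauchy's formula for $\log g$ gives
$\|D\xi\|_{L^2_2(X_0)}\leq C\ell$. So $s\mapsto e^{s\xi}De^{-s\xi}$ is a second
path from $D_0$ to $D_1$ in the ball, of length $O(\ell)$. By lemma
\ref{l_beta}, the integral of $\beta$ along it is
$\int_{\partial X_0}\tr(\theta^{ss}\xi)$. The two paths bound a cone of area
$O(\ell^2)$, on which $d\beta$ is bounded. Hence $\int_0^1\beta(\dot D_s)ds$ is
also given by the right side of (\ref{second}), and the difference is
$O(\ell^2)$.
\end{proof}

\section{The Betti moduli space}\label{s_B}

\begin{lemma}\label{l_normal}
The variety $\MB$ is normal.
\end{lemma}
\begin{proof}
We reduce to Crawley-Boevey's theorem \cite{CB03}: the reduction at level zero
of the representation space of a doubled quiver, with its reduced structure,
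is normal. The same strategy is used for ordinary character varieties in
\cite{BS21}.

Let $s$ be the semisimple part of an element of $\cC$, and $Z$ its centralizer
in $H$, a product of general linear groups. Then
$\bar\cC=H\times_Zs\exp\bar\cO$ for a nilpotent orbit $\cO$ in the Lie algebra
$\fz$ of $Z$. So $\MB=\mu^{-1}(s\exp\bar\cO)\spq Z$.

Let $\fz_\epsilon$ consist of the elements with small eigenvalues. The set
$s\exp\fz_\epsilon$ is transverse to the $H$-orbits. So
$Y=\mu^{-1}(s\exp\fz_\epsilon)$ is a Stein manifold, and along it
$T\cR=TY\oplus\fz^\perp$. The moment map axiom makes these two summands
orthogonal for the quasi-Hamiltonian $2$-form. Therefore the three axioms
restrict to $Y$, which is a quasi-Hamiltonian $Z$-space (this is the
cross-section theorem of \cite[section 7]{AMM98}). By
\cite[section 3]{AMM98}, after adding to the $2$-form the pullback of a
$2$-form on $\fz_\epsilon$, it is a Hamiltonian $Z$-space with moment map
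$\log(s^{-1}\mu)$.

By \cite{KP79}, $\bar\cO$ is the reduction of the representation space $V$ of a
doubled quiver of type $A$, by a product $Z'$ of general linear groups. So $\MB$
is the reduction of $Y\times V$ by $Z\times Z'$ at level zero. By the
holomorphic symplectic slice theorem \cite{Lo06,Ma22}, its germ at a closed
orbit is the germ at the origin of the reduction of the symplectic slice
representation by the stabilizer.

A point of $Y\times V$ is a tuple of linear maps, and its stabilizer is the unit
group of their endomorphism algebra. For a closed orbit this group is
reductive, hence equal to $\prod GL_{n_i}$. The slice is a subquotient of a sum
of representations $\mathrm{Hom}(\bC^{n_i},\bC^{n_j})$. Being symplectic, it is
the representation space of a doubled quiver, up to adding a trivial summand.
This does not affect normality.
\end{proof}

\section{The Dolbeault moduli space}\label{s_Dol}

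The Higgs fields of our type preserve the filtration and have poles of order at
most some fixed $n$. So $\MD$ is a subset of Yokogawa's moduli space
\cite{Yo93} of semistable parabolic Higgs bundles with field valued in
$K_X(nP)$. (Real weights can be replaced by rational ones with the same
stability conditions.) We give it the induced classical topology.

\begin{lemma}\label{l_Dol}
The bijection $\Mh\to\MD$ is a homeomorphism.
\end{lemma}
\begin{proof}
The characteristic polynomial is continuous on $\MD$ and proper on $\Mh$, so it
suffices to prove continuity. Let $D_j\to D$. Near a puncture take a
holomorphic frame $(v^i)$ of the limit, adapted to its filtration, with weights
$\alpha_i$. Fix a small $\epsilon>0$. By lemma \ref{l_main}, for a fixed large
$N$ the metrics $e^{2(\alpha_i-\epsilon)y}y^Nh$ have curvature at least $y^{-2}$
on the end, for all $j$. By H\"ormander's theorem we can solve $\db_ju=f$ with
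$\|u\|\leq C\|yf\|$ in the corresponding $L^2$-norm.

Cut $v^i$ off at height $R$, and correct it to a $\db_j$-holomorphic section.
The error is small if first $R$ and then $j$ is large. We obtain holomorphic
sections $v_j^i$ converging to $v^i$ in $C^\infty_{loc}$. Their weight is at
least $\alpha_i-\epsilon$, hence at least $\alpha_i$, because the set of weights
is fixed.

The connection on $\det E$ is flat. So the flux of
$\log|v^1_j\wedge\dots\wedge v^r_j|+y\sum\alpha_i$ through a fixed circle counts
the zeros of this determinant, including the one at the puncture. It is an
integer tending to zero. Thus $(v^i_j)$ is an adapted frame for large $j$.

Using these frames near the punctures, we get convergent $\db$-operators on a
fixed smooth bundle over $X$, with fixed flags. The Higgs fields converge on
annuli and have poles of bounded order, so they converge near the punctures too.
Hence the points of the moduli space converge.
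\end{proof}

A polystable point need not be a limit of points of $\cM$. It becomes one after
adding punctures. Suppose that we add finitely many punctures with $\omega=0$,
weight $0$, and some nilpotent classes. We obtain spaces $\cM'$ and $\MD'$, with
$\MD\subset\MD'$, and (\ref{phase}) still holds.

\begin{lemma}\label{l_extra}
For every $p\in\MD$, one can add such punctures so that $p$ lies in the closure
of $\cM'$.
\end{lemma}
\begin{proof}
Write $p=(E,\theta)$. Let $\End_{\geq0}$ and $\End_{>0}$ be the sheaves of
endomorphisms which preserve, respectively strictly increase, the filtration.
Let $A=H^0(X,\End_{\geq0})$. Serre duality gives
$H^1(\End_{>0}\otimes K_X(P))=A^*$. So a collection of graded residues at $P$,
and of residues at further points, comes from a logarithmic form $\varphi$ with
values in $\End_{\geq0}$ if and only if
\begin{equation}\label{residue}
\sum\tr(\zeta\,\mathrm{Res}\,\varphi)=0\qquad\textrm{for all }\zeta\in A .
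\end{equation}

Choose $z_1,z_2\in X^*$ and identify their fibres by parallel transport. Take
nilpotent endomorphisms $\nu_1,\nu_2$ of these fibres with no common proper
invariant subspace. An element of $A$ which is orthogonal to all nilpotent
endomorphisms over an open set is scalar. So we can find further distinct points
$z_j$ and nilpotents $\nu_j$, $j\geq3$, such that the linear forms
$\tr(\zeta(z_j)\nu_j)$ span the annihilator of the identity in $A^*$.

Choose $n^i_{k,\alpha}\to0$ such that $N_{k,\alpha}+n^i_{k,\alpha}$ lies in the
prescribed class, and nonzero numbers $\epsilon_i\to0$. Prescribe the residues
$n^i_{k,\alpha}$ at $P$ (block diagonally, in a Galois invariant way), and
$\epsilon_i\nu_1$, $\epsilon_i\nu_2$ at $z_1$, $z_2$. These are traceless. So we
can satisfy (\ref{residue}) by adding residues $c^i_j\nu_j$, with $c_j^i\to0$, at
the other $z_j$. We get forms $\varphi_i\to0$. Along a subsequence, the classes
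of the new residues are constant.

The field $\theta+\varphi_i$ is good and has the prescribed type at $P$. Indeed,
it differs from a block diagonal field of that type by a section of
$\End_{>0}\,dz/z$. The inverse of $\ad\theta$ on off-diagonal blocks preserves
the filtration. So successive conjugations remove the off-diagonal part, and
change the diagonal blocks only by sections of $\End_{>0}\,dz/z$.

Suppose that infinitely many $(E,\theta+\varphi_i)$ have a proper invariant
subbundle $F_i$ of parabolic degree $\geq0$. A subsequence converges in the Quot
scheme to a $\theta$-invariant subsheaf $F$. Its saturation has parabolic degree
$\geq0$, with strict inequality unless $F$ is saturated. As $p$ is polystable,
$F$ is a subbundle of degree zero. It is thus a summand of the harmonic bundle,
and is preserved by parallel transport. Its fibres at $z_1,z_2$ are limits of
those of $F_i$, so they are invariant under $\nu_1,\nu_2$. This is a
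contradiction. Hence $(E,\theta+\varphi_i)\in\cM'$ for large $i$.
\end{proof}

\section{Proof of the theorems}\label{s_proof}

We identify $\Mh$ with $\MD$ by lemma \ref{l_Dol}.

\begin{proof}[Proof of theorem \ref{th:homeo}]
By lemmas \ref{l_proper} and \ref{l_normal}, it remains to show that $\St^{-1}$
is continuous at $\St(p)$ for each $p$.

Suppose first that $p$ is in the closure of $\cM$. Let $U$ be a compact
neighborhood of $p$. Take a connected open neighborhood $W$ of $\St(p)$ disjoint
from the compact set $\St(\partial U)$. By normality, the nonempty Zariski open
subset $W^\circ=W\cap\MB^\circ$ is connected and dense in $W$. By theorem
\ref{t_hk}, $\St^{-1}(W^\circ)$ is connected. It meets $U$ and avoids
$\partial U$, so it lies in $U$. By compactness $W\subset\St(U)$, which proves
the continuity.

For general $p$, add punctures as in lemma \ref{l_extra}. If
$\St(x_n)\to\St(p)$, the first case gives $x_n\to p$ in $\MD'$. The
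characteristic polynomials then converge, so $(x_n)$ is relatively compact in
$\Mh$. Its only possible limit is $p$. The last sentence of the theorem follows
from theorem \ref{th:main}, proved below.
\end{proof}

Since $\MB$ is normal, its irreducible components are its connected components.
So the closure $\bar\cM$ of $\cM$ is the union of the components which meet
$\cM$. We now identify $\Mh$ with $\MB$. Let $W\subset\bar\cM$ be an open set on
which theorem \ref{t_iso} holds. Let $\rho:\tilde W\to W$ be a projective
resolution of singularities which is an isomorphism over $W\cap\cM$, and put
$\Sigma=\rho^{-1}(W-\cM)$. The fibres of $\rho$ are connected, by normality.

\begin{lemma}\label{l_disc}
There are $C$ and $\kappa>0$ with the following property. Let $f$ be a
holomorphic map from the unit disc to $\tilde W$, with image not contained in
$\Sigma$. Let $a(s)$ be the $\Omega_I$-area of $f$ on
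$\{|t|<s\}-f^{-1}(\Sigma)$. Then $a(1/2)\leq C$, and for $s\leq1/2$ and
$t,t'\notin f^{-1}(\Sigma)$ of modulus at most $1/8$,
$$a(s)\leq Cs^{2\kappa}a(1/2),\qquad
d(f(t),f(t'))\leq C\,a(1/2)^{1/2}\,|t-t'|^\kappa .$$
\end{lemma}
\begin{proof}
Let $e$ be the area density of $f$. Then $|f^*\Lambda|\leq C\sqrt e$. For a
cut-off function $\chi$ supported off the discrete set $f^{-1}(\Sigma)$, Stokes'
formula gives $\int\chi^2e\leq C\int\chi|d\chi|\sqrt e$. Hence
$\int\chi^2e\leq C\int|d\chi|^2$. Since points have zero capacity,
$a(1/2)\leq C$, and the equation $df^*\Lambda=f^*\Omega_I$ holds across
$f^{-1}(\Sigma)$.

Let $\ell(s)$ be the length of the image of the circle $|t|=s$. For almost every
$s$, theorem \ref{t_iso} and the Cauchy--Schwarz inequality give
$$a(s)=\oint_{|t|=s}f^*\Lambda\leq C\ell(s)^2\leq2\pi C\,s\,a'(s).$$
This integrates to the first inequality. The same bound holds for discs with
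other centres. The function $t\mapsto d(f(t),f(t'))$ has gradient at most
$\sqrt e$, so Morrey's Dirichlet growth theorem gives the second inequality.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:main}]
Let $\hat\cM$ be the metric completion. In a chart of $\tilde W$, two nearby
points outside $\Sigma$ lie on a linear disc of fixed radius. By lemma
\ref{l_disc}, the map $\tilde W-\Sigma\to(\cM,d)$ is locally H\"older. So it
extends to a continuous map $\hat\rho:\tilde W\to\hat\cM$. We claim that
$\hat\rho$ is constant on the fibres of $\rho$.

Let $n=\dim_\bC\tilde W$. Slice a chart by lines parallel to the axes, and use
lemma \ref{l_disc}. This shows that $\Omega_I$ has locally integrable
coefficients on $\tilde W$, with mass $O(s^{2n-2+2\kappa})$ on balls of radius
$s$. Since $\Lambda$ is bounded for the K\"ahler metric, its coefficients are
locally $L^2$. The analytic set $\Sigma$ has zero capacity, so
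$\Omega_I=d\Lambda$ as currents on $\tilde W$. Thus $\Omega_I$ is an exact
positive $(1,1)$-current. By the mass bound, its local potentials $u$ are
continuous.

Consider a holomorphic map from a compact Riemann surface into a fibre of
$\rho$. As the potentials are continuous, $\Omega_I$ pulls back to a positive
measure. Its total mass is the degree of the class $[\Omega_I]=0$. So $u$ is
harmonic along the curve. Take a small disc $f$ of this curve, and translate it
in a chart to discs $f_j\to f$ not contained in $\Sigma$. Then $u\circ f_j$
converges uniformly to a harmonic function, so the areas $a(1/2)$ of the $f_j$
tend to zero. By lemma \ref{l_disc}, $\hat\rho\circ f$ is constant near the
centre. So $\hat\rho$ is constant on the curve. A fibre is connected and
projective, so any two of its points are joined by a chain of curves. This proves
the claim.

As $\rho$ is proper and onto, $\hat\rho$ descends to $W$. Therefore the identity
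of $\cM$ extends to a continuous map $j:\bar\cM\to\hat\cM$. By the second part of
lemma \ref{l_bounded}, $j$ is injective. By the first part, it is surjective and
the preimages of closed balls are compact. So $j$ is a homeomorphism. Together
with theorem \ref{t_hk}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of corollary \ref{th:cor}]
At an irreducible point of $\cR$ the stabilizer consists of the scalars. So
$\mu$ is a submersion onto the hypersurface on which the product of the
determinants is fixed. Hence every irreducible point of $\MB$ is a limit of points
of $\MB^\circ$. This settles the case without strictly polystable points.

Suppose that the genus is $g\geq2$ and that $\MB$ is nonempty. The variety
$\mu^{-1}(\bar\cC)$ is given by one relation $\prod_1^g[A_i,B_i]=M$. Here
$M\in SL_r$ is a function of the Stokes matrices, connection matrices and formal
monodromies, which range over an irreducible variety.

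By the Frobenius formula, the number of solutions in $G=SL_r(\mathbf{F}_q)$ for
given $M$ is $|G|^{2g-1}\sum_\chi\chi(M)\chi(1)^{1-2g}$. This is
$|G|^{2g-1}(1+o(1))$ uniformly in $M$, because
$\sum_{\chi\neq1}\chi(1)^{-2}\to0$ as $q\to\infty$ \cite{LS05}. By the
Lang--Weil estimate and reduction modulo primes, all fibres of the product of
commutators $SL_r^{2g}\to SL_r$ are irreducible of the expected dimension. So
this map is flat. It follows that $\mu^{-1}(\bar\cC)$, and hence $\MB$, is
irreducible.

Finally, every element of $SL_r$ is a commutator. So we can choose $A_1,B_1$
generating the matrix algebra, choose any formal monodromy in $\bar\cC$, and
solve for $A_2,B_2$. Thus $\MB^\circ$ is nonempty, hence dense. If some residue
is not semisimple, then $\bar\cC\neq\cC$, and the same construction gives a point
outside $\MB^\circ$.
\end{proof}

\subsubsection*{An example}

Take rank $3$ and four tame punctures on $P^1$, with all $\lambda_k$ imaginary, so
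that (\ref{phase}) holds. At three punctures take $\omega=0$, weight $0$, and a
nilpotent residue of rank one. The monodromies there are transvections. Choose the
type at the fourth so that their product is conjugate to
$$M=(1+E_{12})(1+E_{23})(1+E_{31}).$$
The characteristic polynomial of $M$ is $x^3-4x^2+3x-1$. Its roots are distinct,
different from $1$, and have product $1$.

The variety $\MB$ is nonempty by construction. On a proper subrepresentation, the
three unipotent monodromies would force $M$ to have determinant $1$. Then $1$ would
be an eigenvalue of $M$, so every point is irreducible. If one of the three
monodromies were trivial, the other two would have a common fixed vector, which is
also excluded. So $\MB=\MB^\circ$, of complex dimension $3\cdot4+6-2\cdot8=2$. By
theorem \ref{th:main} its metric is complete, although three of the residues are
not semisimple.

\end{document}
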